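\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\Cu}{\mathrm{Cu}}
\newcommand{\Ped}{\mathrm{Ped}}
\newcommand{\Her}{\mathrm{Her}}
\newcommand{\Inv}{\mathrm{Inv}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\ep}{\epsilon}

\begin{document}

\title[Classification by the Cuntz semigroup]{Classification of C$^*$-algebras without $K_1$ obstructions by the Cuntz semigroup}
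\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Cuntz semigroup, together with the class of the unit, is a complete isomorphism invariant for unital, separable, nuclear, $\Z$-stable C$^*$-algebras of stable rank one whose ideals have trivial $K_1$ and satisfy the UCT. Nothing is assumed about the primitive ideal space, the real rank, or the existence of an inductive limit decomposition. The result is deduced from a classification by the $K_0$-groups and the traces of ideals, for which stable rank one can be weakened to the vanishing of $K_1$ on subquotients.
\end{abstract}

\maketitle

\section*{Introduction}

Unital, simple, separable, nuclear C$^*$-algebras that absorb the Jiang-Su algebra $\Z$ and satisfy the universal coefficient theorem (UCT) are classified by K-theory and traces. This theorem is the work of many hands; see \cite{CGSTW} for a proof and its history. In the stably finite case the Cuntz semigroup $\Cu(A)$ encodes $K_0$, the traces and their pairing in a single ordered semigroup (\cite{BPT}, \cite{ADPS}), so it is a complete invariant when $K_1$ vanishes. Unlike the Elliott invariant, $\Cu(A)$ also records the ideals of $A$ and the Cuntz semigroups of all ideals and quotients. This makes it the natural candidate for an invariant of non-simple algebras, and a basic problem is to find out how much it classifies.

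Non-simple $\mathcal O_\infty$-stable nuclear algebras, which are traceless, are classified by Kirchberg's theorem (see \cite{G3}). In the presence of traces, the Cuntz semigroup has been shown to classify algebras that are given by a concrete model: AI algebras (\cite{CE}), limits of one dimensional noncommutative CW complexes with trivial $K_1$ (\cite{Rob}), and certain continuous fields of AI algebras (\cite{Can}). Antoine, Bosa and Perera \cite{ABP} singled out the condition of having \emph{no $K_1$ obstructions}, that is, stable rank one and trivial $K_1$ for every ideal. They computed the Cuntz semigroup of continuous fields with such fibers over one dimensional spaces, and used this to recast the classification of fields of AF algebras in \cite{DEN}. These results suggest that, under the usual regularity assumptions, $\Cu$ should classify whenever there is no $K_1$ for it to miss, whether or not a model is given.

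We prove that this is so. Let $A$ and $B$ be unital, separable, nuclear, $\Z$-stable C$^*$-algebras without $K_1$ obstructions whose ideals satisfy the UCT. Then $A\cong B$ if, and only if, there is an isomorphism $\Cu(A)\cong\Cu(B)$ that preserves the class of the unit (Theorem \ref{main}, which has a non-unital version as well). The ideal lattice, the real rank and the pairing of $K_0$ with traces are all unrestricted, and $K_0$ may have torsion. This follows from Theorem \ref{classification}, where every isomorphism of the $K_0$-groups and traces of ideals is lifted, uniquely up to approximate unitary equivalence. That theorem also covers algebras having both finite and purely infinite subquotients. When all K-theory vanishes it specializes to the classification by trace cones conjectured by Robert (see \cite{STW} and Corollary \ref{stable}). We claim no priority for that special case; our concern is the general one.

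The proof follows the trace-kernel method of Schafhauser (\cite{Sch}, \cite{CGSTW}). The difficulty is that a non-simple algebra has no single trace-kernel ideal: a trace may be finite on one ideal and infinite on a larger one, and an error that is negligible for the larger ideal may not be so for the smaller. We therefore use one trace-kernel ideal for each ideal (Section 2). Modulo all of these at once, we prove tracial existence and uniqueness results, and a stable uniqueness theorem obtained by induction over finite lattices of ideals (Section 3). The remaining errors are absorbed by a non-simple form of property (SI) of Matui and Sato \cite{MS} (Section 4). To establish it we combine Kirchberg's separation theorem for cones of completely positive maps with the use of semicircular coefficients, an idea that goes back to Haagerup \cite{Ha}. The classification is then carried out inside relative commutants (Section 5). The K-theoretic input is Bentmann's universal coefficient theorem \cite{Ben}.

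\section{Preliminaries}

\subsection{Cuntz semigroup, ideals and traces}
We refer to \cite{GP} for the basic theory of $\Cu(A)$. Ideals are closed and two-sided, $I(c)$ is the ideal generated by $c$, and $\tilde A$ is obtained by adjoining a new unit. A \emph{trace} is lower semicontinuous with values in $[0,\infty]$, and $d_\tau(a)=\lim_n\tau(a^{1/n})$. The Pedersen ideal $\Ped(I)$ contains the hereditary subalgebra generated by any of its finite subsets. If $c\geq0$ and $d\in\Ped(I(c))_+$, there is a constant $C$ with $d_\tau(d)\leq C\tau(c)$ for all traces $\tau$. We write $I\ll J$ if $I\subseteq I(d)$ for some $d\in\Ped(J)_+$. The cone of densely finite traces on $I$, with the topology of pointwise convergence on $\Ped(I)$, is denoted by $T(I)$. It pairs with $K_0(I)$.

\begin{definition}
A C$^*$-algebra has \emph{no $K_1$ obstructions} if it has stable rank one and $K_1(I)=0$ for every ideal $I$. It is \emph{admissible} if it is separable and nuclear, its ideals satisfy the UCT, and $K_1(J/I)=0$ for all ideals $I\subseteq J$.
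\end{definition}

In an admissible algebra every subquotient satisfies the UCT, and the sequences $0\to K_0(I)\to K_0(J)\to K_0(J/I)\to0$ are exact. Invertible elements lift in stable rank one, so the absence of $K_1$ obstructions implies that $K_1(J/I)=0$ for all $I\subseteq J$.

\begin{definition}
The invariant $\Inv(A)$ consists of the lattice of ideals $I$ of $A$, the groups $K_0(I)$, the cones $T(I)$, their pairings, and the maps induced by inclusions of ideals. Thus an isomorphism $\Inv(A)\to\Inv(B)$ is a lattice isomorphism $I\mapsto I'$ together with group isomorphisms $\kappa\colon K_0(I)\to K_0(I')$ and linear homeomorphisms $\gamma\colon T(I')\to T(I)$, compatible with inclusions and pairings. It is \emph{unital} if $\kappa[1_A]=[1_B]$.
\end{definition}

\begin{proposition}\label{cuinv}
Let $A$ and $B$ be unital, separable, nuclear C$^*$-algebras without $K_1$ obstructions. Every isomorphism $\Cu(A)\to\Cu(B)$ that maps $[1_A]$ to $[1_B]$ induces a unital isomorphism $\Inv(A)\to\Inv(B)$.
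\end{proposition}

\begin{proof}
The semigroup $\Cu(A)$ determines the ideals $I$ and the semigroups $\Cu(A/I)$. As quasitraces on exact algebras are traces \cite{Ha}, it also determines the cones $T(I)$, by \cite[Sections 3 and 4]{ERS}. In stable rank one the compact elements are the Murray-von Neumann classes of projections. So we recover $K_0(A)$, $K_0(A/I)$, and the kernel $K_0(I)$ of $K_0(A)\to K_0(A/I)$.

It remains to recover $\tau(g)$ for $\tau\in T(I)$ and $g\in K_0(I)$. Write $g=[e]-n[1]$, where $e$ is a projection over $\tilde D$ and $D=\Her(d)$ with $d\in\Ped(I)_+$. In $\Cu(\tilde D)$ we have $[e]\leq n[1]+w$ for a multiple $w$ of $[d]$. Since $[e]$ is compact, $[e]+u=n[1]+w$ for some $u\in\Cu(D)$. As $\tau$ is bounded on $D$, we get $\tau(g)=d_\tau(w)-d_\tau(u)$. Now suppose that $g=[p]-[q]$ in $K_0(A)$ and that $[p]+u_1=[q]+w_1$, where $d_\tau$ is finite on $u_1,w_1\in\Cu(I)$. Compact elements cancel from sums in stable rank one, so $u+w_1=u_1+w$. Hence $\tau(g)=d_\tau(w_1)-d_\tau(u_1)$, a formula that refers only to $\Cu(A)$.
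\end{proof}

\subsection{$\Z$-stability and nuclearity}
We fix a positive contraction $\ell\in\Z$ whose distribution under the trace $\tau_\Z$ is Lebesgue measure on $[0,1]$. Tensoring with $\Z$ or with the compact operators $\K$ does not change $\Inv$, and preserves admissibility.

\begin{theorem}\label{Zfacts}
Let $B$ be a $\Z$-stable C$^*$-algebra.
\begin{enumerate}[\rm(i)]
\item {\rm(\cite{TW})} If $B$ is separable, then $b\mapsto b\otimes1$ is approximately unitarily equivalent to an isomorphism $B\to B\otimes\Z$.
\item {\rm(Strict comparison; \cite{Ror}, \cite{ERS}, \cite{Ha})} If $B$ is exact, $a,b\in(B\otimes\K)_+$, $t<1$ and $d_\tau(a)\leq t\,d_\tau(b)$ for all traces $\tau$, then $a\precsim b$.
\item {\rm(\cite{Ji})} If $B$ is unital, then full projections with the same class in $K_0(B)$ are equivalent.
\end{enumerate}
\end{theorem}

The next two statements are standard consequences of Connes' theorem.

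\begin{theorem}\label{connes}
Let $D$ be separable and nuclear.
\begin{enumerate}[\rm(i)]
\item {\rm(\cite{Br})} For each tracial state $\mu$ on $D$ there are completely positive contractive (c.p.c.) maps $\lambda_n\colon D\to M_{d_n}$ with $\mathrm{tr}\,\lambda_n(b)\to\mu(b)$ and $\mathrm{tr}(\lambda_n(b^2)-\lambda_n(b)^2)\to0$ for $b\in D_+$.
\item {\rm(\cite{CGNN})} Two $^*$-homomorphisms from $D$ to a finite von Neumann algebra that agree under the center-valued trace are approximately unitarily equivalent in the strong$^*$ topology.
\end{enumerate}
\end{theorem}

A cone $\mathcal S$ of completely positive maps $A\to D$ is \emph{operator convex} if it contains $\sum_{i,j}d_i^*\psi(a_i^*\cdot a_j)d_j$ whenever $\psi\in\mathcal S$, $a_i\in\tilde A$ and $d_i\in D$.

\begin{theorem}[Kirchberg; see {\cite[Theorem 2.5]{G2}}]\label{separation}
Let $A$ be nuclear and let $\mathcal S$ be a point-norm closed operator convex cone of maps $A\to D$. For $a\in A_+$, let $\mathcal S(a)$ be the ideal generated by $\{\psi(a)\mid\psi\in\mathcal S\}$. A completely positive map $\eta\colon A\to D$ belongs to $\mathcal S$ provided $\eta(a)\in\mathcal S(a)$ for all $a\in A_+$.
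\end{theorem}

Note that $\mathcal S(b)\subseteq\mathcal S(a)$ whenever $b\in I(a)_+$.

\subsection{KK-theory}
A \emph{Cuntz pair} is a pair of $^*$-homomorphisms $\alpha,\beta$ from $S$ to a C$^*$-algebra containing $H$ as an ideal, such that $(\alpha-\beta)(S)\subseteq H$. It has a class in $KK(S,H)$, and induces a map $K_0(S)\to K_0(H)$.

\begin{proposition}\label{DE}
Let $S$ be separable, nuclear and satisfy the UCT. Suppose that $K_1(H)=0$, that $K_0(H)$ is divisible, and that the Cuntz pair $(\alpha,\beta)$ induces the zero map on $K_0$. Let $\sigma$ be a faithful representation of $S$ on a separable Hilbert space, with infinite multiplicity and infinite dimensional null space. Then $\alpha\oplus\sigma$ and $\beta\oplus\sigma$ are approximately unitarily equivalent through unitaries in $1+H\otimes\K$.
\end{proposition}

\begin{proof}
The hypotheses pass to a suitable separable subalgebra of $H$ that is invariant under $\alpha(S)$ and contains $(\alpha-\beta)(S)$, so we may assume that $H$ is separable. The UCT gives $KK(S,H)=\mathrm{Hom}(K_0(S),K_0(H))$, whence $[\alpha,\beta]=0$. By \cite[Theorem 6]{Kas}, $\sigma\colon S\to\mathcal M(H\otimes\K)$ is absorbing. Now apply the stable uniqueness theorem of \cite{DE}.
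\end{proof}

Suppose that a finite lattice $\Lambda$ is realized as a sublattice $\{A(V)\}$ of the ideals of $A$ and as a sublattice $\{B(V)\}$ of those of $B$, both containing zero and the whole algebra. A $^*$-homomorphism $\sigma\colon A\to\mathcal M(B)$ is \emph{$\Lambda$-equivariant} if $\sigma(A(V))B\subseteq B(V)$ for all $V\in\Lambda$.

\begin{proposition}\label{bentmann}
In this situation, let $A$ and $B$ be admissible and let $B$ be stable.
\begin{enumerate}[\rm(i)]
\item Every compatible family of homomorphisms $K_0(A(V))\to K_0(B(V))$, $V\in\Lambda$, is induced by a Cuntz pair of $\Lambda$-equivariant maps $A\to\mathcal M(B)$.
\item If such a Cuntz pair $(\alpha,\beta)$ induces the zero family, there is a $\Lambda$-equivariant $\sigma$ such that $\alpha\oplus\sigma$ and $\beta\oplus\sigma$ are approximately unitarily equivalent through unitaries in $1+M_2(B)$.
\end{enumerate}
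\end{proposition}

\begin{proof}
The lattice $\Lambda$ is the topology of a finite $T_0$ space $X$, and $A$, $B$ are C$^*$-algebras over $X$. By admissibility, $A$ is in the bootstrap class of \cite{MN} and all its boundary maps vanish. For such algebras, \cite{Ben} provides an exact sequence
\[
0\to\mathrm{Ext}^1(XK(A)[1],XK(B))\to KK_*(X;A,B)\to\mathrm{Hom}(XK(A),XK(B))\to0,
\]
where $XK$ is the diagram of K-groups of the ideals attached to the minimal open neighborhoods of points. As all $K_1$-groups vanish, the Ext term is zero in even degree. By the Mayer-Vietoris sequence, each $K_0(A(V))$ is generated by groups in the diagram. Hence $KK_0(X;A,B)$ is the group of compatible families. Now (i) is the Cuntz pair picture of $KK(X;A,B)$, and (ii) is the ideal-related stable uniqueness theorem; see \cite{G3} and \cite[Theorem C]{Sz}.
\end{proof}

\section{Trace-kernel ideals}

In this section we attach a trace-kernel ideal to each member of a basis of ideals, and we determine the K-theory of the resulting quotients.

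Until the end of the proof of Proposition \ref{existence} we use the following notation. The algebra $A$ is unital and admissible, $B$ is admissible, stable and $\Z$-stable, and $(\kappa,\gamma)$ is an isomorphism $\Inv(A)\to\Inv(B)$. We identify the two ideal lattices, and write $A(V)$ and $B(V)$ for the ideals that correspond to an element $V$.

Let $(d_k)$ enumerate the elements $(b-q)_+$, where $q>0$ is rational and $b$ runs through a countable dense set of positive contractions in $B$. If $I\ll J$, then $I\subseteq I(d_k)$ for some $d_k\in\Ped(J)$. Let $\cL$ be the lattice generated by $0$, $B$ and the ideals $I(d_k)$. Being countable and distributive, it is an increasing union of finite sublattices $\Lambda_n$ containing $0$ and $B$. Every ideal $J$ is the closure of the directed union of the $V\in\cL$ with $V\ll J$, and the relation $\ll$ can be interpolated by members of $\cL$.

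Choose $0<t_k\leq2^{-k}$ such that $t_k\tau(d_k)\leq2^{-k}\tau(d_j)$ for all traces $\tau$, whenever $j<k$ and $d_k\in\Ped(I(d_j))$. For $V\in\cL$ put
\[
z_V=\sum_{d_k\in\Ped(B(V))}t_kd_k,\qquad \Delta_V=\{\tau\in T(B(V))\mid\tau(z_V)\leq1\}.
\]
The element $z_V$ is full in $B(V)$, so $\Delta_V$ is compact and convex. We have $z_V\leq z_W$ if $V\subseteq W$. Moreover, for $c\in B_+$,
\begin{equation}\label{zsmall}
V\ll I(c)\ \Longrightarrow\ \text{there is $C$ with $\tau(z_V)\leq C\tau(c)$ for all traces $\tau$.}
\end{equation}

Write $D_\infty=\ell^\infty(D)/c_0(D)$, and put $\fM=\mathcal M(B)_\infty$, $\fB=B_\infty$ and $\fB(V)=B(V)_\infty$. For $y\in B(V)$ and $x\in\mathcal M(B)$, let
\[
\|y\|_V=\sup_{\tau\in\Delta_V}\tau(y^*y)^{1/2},\qquad |x|_V=\inf_{y\in B(V)}\big(\|x-y\|+\|y\|_V\big).
\]
The \emph{trace-kernel ideal} of $V$ and the corresponding quotient are
\[
J(V)=\{(x_n)\in\fM\mid |x_n|_V\to0\},\qquad E(V)=\fB(V)/J(V).
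\]
Each $J(V)$ is an ideal of $\fM$, and $J(V)\subseteq J(W)$ if $V\subseteq W$. A bounded sequence $(x_n)$ in $B(V)$ belongs to $J(V)$ if, and only if, $\tau((|x_n|-\ep)_+)\to0$ uniformly on $\Delta_V$ for every $\ep>0$.

A sequence $(\tau_n)$ in $\Delta_V$ and a free ultrafilter $\omega$ define a \emph{limit trace} on $\fB(V)$ by $\tau(x)=\sup_{\ep>0}\lim_\omega\tau_n((x_n-\ep)_+)$. It descends to $E(V)$, and its restriction to $B(V)$ is $\lim_\omega\tau_n$.

We adopt two conventions. First, we freely replace $B$ by $M_k(B)$, $B\otimes\K$ or $B\otimes\Z$, keeping the same $\cL$ and the same sets $\Delta_V$. The phrase \emph{after tensoring with $\Z$} means that we make the last replacement and tensor all given data with $1_\Z$. Second, we use Kirchberg's \emph{$\ep$-test} (see \cite[Lemma 3.1]{KR}). Given sets $X_n$ and functions $f_{k,n}\colon X_n\to[0,\infty]$, suppose that for all $m$ and $\ep>0$ there is $(x_n)$ with $\limsup_nf_{k,n}(x_n)<\ep$ for $k\leq m$. Then there is $(x_n)$ with $\lim_nf_{k,n}(x_n)=0$ for all $k$. Membership in $\fB(V)$ and in $J(V)$ are conditions of this form.

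The next lemma is an elementary relative of the local-to-global arguments for traces in \cite{CETWW}.

\begin{lemma}\label{average}
Let $V_1,\dots,V_r\in\cL$ and let $\Omega\subseteq B$ be convex. Let $c_i\colon\Omega\to\Ped(B(V_i))_+$ be continuous maps such that $\tau(c_i(v))$ is bounded for $\tau\in\Delta_{V_i}$ and $v$ in any given segment. Suppose that for each $(\tau_i)\in\prod\Delta_{V_i}$ there is $v\in\Omega$ with $\sum_i\tau_i(c_i(v))<\ep$. Then there is a continuous path $v\colon[0,1]\to\Omega$ with
\[
\sum_i\int_0^1\tau_i(c_i(v(t)))\,dt<\ep\quad\text{for all }(\tau_i)\in\prod\Delta_{V_i}.
\]
\end{lemma}

\begin{proof}
Each $v$ defines a continuous affine function on the compact convex set $\prod\Delta_{V_i}$. By the minimax theorem, some convex combination $\sum_js_j\sum_i\tau_i(c_i(v_j))$ is uniformly less than $\ep$. Take a path that rests at $v_j$ for a time slightly less than $s_j$, and crosses the segment from $v_j$ to $v_{j+1}$ in between.
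\end{proof}

We regard the path as an element $v$ of $B\otimes C^*(1,\ell)\subseteq B\otimes\Z$. In our applications $c_i$ is given by algebraic operations and functional calculus, so the integral equals $(\tau_i\otimes\tau_\Z)(c_i(v))$.

\begin{proposition}\label{quotient}
Let $V\in\cL$ and $E=E(V)$. Let $E_b$ be the ideal of $E$ generated by the projections on which all limit traces are finite.
\begin{enumerate}[\rm(i)]
\item For $h\in E_+$ and $0<s<t$ there is a projection $P\in\Her((h-s/2)_+)$ with $P(h-t)_+=(h-t)_+$. In particular, $E$ has real rank zero.
\item If $H\subseteq E$ is a hereditary subalgebra, then $K_1(H)=0$, $K_0(H)$ is divisible, and $K_0(H)\to K_0(E)$ is injective.
\item Limit traces separate the elements of $K_0(E_b)$. If $R\in E_b$ is a projection and a self-adjoint $h\in RER$ is annihilated by all limit traces, then it is annihilated by all bounded traces on $RER$.
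\end{enumerate}
\end{proposition}

\begin{proof}
By Theorem \ref{Zfacts}(i), applied in each coordinate, it suffices to produce the required elements after tensoring with $\Z$. Everything below applies equally to matrices over $E$.

(i): Lift $h$ to $(h_n)$ and put $P_n=g_n(h_n\otimes1-1\otimes(s+(t-s)\ell))$, where $g_n$ is $0$ on $(-\infty,0]$, is $1$ on $[\delta_n,\infty)$, and is linear in between. Then
\[
d_\tau(P_n-P_n^2)\leq\delta_n(t-s)^{-1}d_\tau((h_n-s)_+).
\]
If $\delta_n\to0$ fast enough, $(P_n)$ defines the desired projection.

(ii): By functional calculus, a projection $P\in E$ lifts to positive contractions $p_n\in\Ped(B(V))$ with $d_\tau(p_n-p_n^2)\to0$ uniformly on $\Delta_V$. If $(q_n)$ is such a lift of $Q$, we claim that
\begin{equation}\label{compare}
P\precsim Q\iff\limsup_n\sup_{\tau\in\Delta_V}(\tau(p_n)-\tau(q_n))\leq0.
\end{equation}
If $P\precsim Q$, there is a positive $(j_n)\in J(V)$ with $(p_n-\frac12)_+\precsim q_n\oplus(j_n-\frac14)_+$ for large $n$, and the estimate follows. Conversely, the estimate gives positive numbers $\ep_n\to0$ such that
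\[
d_\tau(p_n)\leq d_\tau((q_n-\tfrac12)_+)+\ep_n\tau(z_V)
\]
for all traces $\tau$. For large $n$, the element $j_n=(2\ep_nz_V\otimes1-1\otimes\ell)_+$ satisfies $d_\tau(j_n)=2\ep_n\tau(z_V)$. Since $d_\tau(p_n)\leq C_n\tau(z_V)$ for some constant $C_n$, strict comparison yields $p_n\precsim(q_n-\frac12)_+\oplus j_n$. So $(p_n-\frac12)_+=v_n^*v_n$, with $v_nv_n^*$ in the hereditary subalgebra generated by the right hand side. The component of $(v_n)$ that corresponds to $(j_n)$ lies in $J(V)$, whence $P\precsim Q$.

By \eqref{compare}, the assignment $P\mapsto(\tau\mapsto\tau(p_n))_n$ embeds the Murray-von Neumann semigroup of $E$ in a real vector space. The subprojection of $P$ given by $(p_n\otimes f_n(\ell))$, where $f_n$ approaches the indicator function of $[0,1/m]$ fast enough, is mapped to $1/m$ times the image of $P$. Since $H$ has an approximate unit of projections, the statements about $K_0$ follow.

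By Morita invariance we may take $H$ to be an ideal. Real rank zero makes $K_1(H)\to K_1(E)$ injective, so we need only show that $K_1(E)=0$. A unitary $u\in1+E$ lifts to contractions $w_n\in1+D_n$, where $D_n\subseteq\Ped(B(V))$ is a hereditary subalgebra and $\|1-|w_n|\,\|_V\to0$. A trace $\tau\in\Delta_V$ is bounded on $D_n$, and in the finite von Neumann algebra $\pi_\tau(D_n)''$ we have $w_n=e^{ih}|w_n|$ with $h=h^*$ and $\|h\|\leq\pi$. Kaplansky's density theorem and Lemma \ref{average} give self-adjoint $h_n\in D_n\otimes\Z$ with $\|h_n\|\leq\pi$ and
\[
\|e^{ih_n}-w_n\otimes1\|_V\leq\|1-|w_n|\,\|_V+1/n.
\]
Thus $u$ is an exponential.

(iii): By \eqref{compare}, projections $P,Q$ over $E_b$ satisfy $P\precsim Q$ as soon as $\tau(P)\leq\tau(Q)$ for all limit traces. This gives the first statement. For the second, approximate $h$ to within $1/m$ by $\frac1m(\sum P_j-\sum Q_j)$, with projections $P_j,Q_j\leq R$. Then $\bigoplus P_j\precsim R\oplus\bigoplus Q_j$, so $\mu(h)\leq2\mu(R)/m$ for every bounded trace $\mu$. Let $m\to\infty$, and apply the same argument to $-h$.
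\end{proof}

\section{Morphisms modulo the trace-kernel ideals}

We now prove existence and uniqueness results that hold modulo all the ideals $J(V)$ simultaneously. In this section $D$ stands for $A$ or $A\otimes \mathrm C(\mathbb T)$, and $D(V)$ for $A(V)$ or $A(V)\otimes \mathrm C(\mathbb T)$.

\begin{definition}
A c.p.c.\ map $\theta\colon D\to\fM$ is \emph{$J$-multiplicative} if, for all $V\in\cL$, we have $\theta(ab)-\theta(a)\theta(b)\in J(V)$ whenever $a$ or $b$ lies in $D(V)$. A \emph{$\gamma$-morphism} is a $J$-multiplicative map $\theta\colon A\to\fB$ such that, for all $V\in\cL$, we have $\theta(A(V))\subseteq\fB(V)$ and $\tau\circ\theta=\gamma(\tau|_{B(V)})$ on $A(V)$ for every limit trace $\tau$ on $\fB(V)$.
\end{definition}

In terms of lifts $\theta_n(a)\in B(V)_+$ of $\theta(a)$, the last condition says that
\begin{equation}\label{uniform}
\sup_{\tau\in\Delta_V}\big|\tau((\theta_n(a)-\ep)_+)-\gamma\tau((a-\ep)_+)\big|\to0\qquad(a\in A(V)_+,\ \ep>0).
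\end{equation}
A $\gamma$-morphism induces a $^*$-homomorphism $A(V)\to E(V)_b$. Since $\kappa$ and $\gamma$ are compatible with the pairings, Proposition \ref{quotient}(iii) shows that its effect on $K_0$ is the composition
\begin{equation}\label{thetaK}
K_0(A(V))\xrightarrow{\ \kappa\ }K_0(B(V))\longrightarrow K_0(E(V)).
\end{equation}

\begin{lemma}\label{bounded}
Let $V\in\cL$, $e\in\Ped(A(V))_+$ and $F=\Her(e)\otimes\Z$. Given $b_1,\dots,b_r\in F_+$ and $\ep>0$, there is a c.p.c.\ map $\lambda\colon F\to\Ped(B(V))$ such that, for all $i$ and all $\tau\in\Delta_V$,
\[
|\tau\lambda(b_i)-(\gamma\tau\otimes\tau_\Z)(b_i)|<\ep,\qquad\tau(\lambda(b_i^2)-\lambda(b_i)^2)<\ep.
\]
\end{lemma}

\begin{proof}
Write $\gamma\tau$ for the bounded trace $\gamma\tau\otimes\tau_\Z$ on $F$. We first claim that the tuple of functions $\tau\mapsto\gamma\tau(b_i)$ is a uniform limit on $\Delta_V$ of tuples $\tau\mapsto\sum_k\mu_k(b_i)\tau(c_k)$, where the $\mu_k$ are bounded traces on $F$ and $c_k\in\Ped(B(V))_+$.

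If not, the Hahn-Banach theorem gives differences $\nu_i$ of multiples of elements of $\Delta_V$ such that $\sum_i\gamma\nu_i(b_i)<0$, while $\sum_i\mu(b_i)\nu_i\geq0$ for every bounded trace $\mu$ on $F$. Let $\tau$ be the sum of the traces involved. Then $\nu_i=\tau(f_i\,\cdot)$ for self-adjoint central contractions $f_i\in\pi_\tau(B(V))''$, and $\sum_i\mu(b_i)f_i\geq0$ for all $\mu$. Given $\delta>0$, take central projections $P_k$ with sum $1$ and characters $\chi_k$ of the center such that $\|(f_i-\chi_k(f_i))P_k\|<\delta$. With $\mu_k=\gamma(\tau(P_k\,\cdot))$ we get
\[
0\leq\sum_{k,i}\mu_k(b_i)\chi_k(f_i)\leq\sum_i\gamma\nu_i(b_i)+\delta\sum_i\gamma\tau(b_i).
\]
For small $\delta$ this is a contradiction, which proves the claim.

We may take the $\mu_k$ to be states. Approximate them by maps $\lambda_k\colon F\to M_d$ as in Theorem \ref{connes}(i), with $d\geq\|c_k\|$. Put $c_k'=g(c_k/d\otimes1-1\otimes\ell)$, where $g$ is a sufficiently steep function as in the proof of Proposition \ref{quotient}(i). Uniformly on $\Delta_V$, the numbers $d\,\tau(c_k')-\tau(c_k)$ and $d\,\tau(c_k'-c_k'^2)$ are as small as we please. Now take $\lambda=\bigoplus_k\lambda_k(\cdot)\otimes c_k'$, and identify $B\otimes\Z\otimes\K$ with $B$.
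\end{proof}

\begin{proposition}\label{trexist}
There exists a $\gamma$-morphism.
\end{proposition}

\begin{proof}
Fix $n$, a number $\ep>0$, and finitely many pairs $(a,V)$, where $V\in\Lambda_n$ and $a\in\Ped(A(V))$ is a positive contraction. List the non-zero members of $\Lambda_n$ as $V_1,\dots,V_m$ in an order that extends inclusion. Let $f_m=1$. Choose $f_{m-1},\dots,f_1$ successively, taking $f_j$ far out in a quasicentral approximate unit of $A(V_j)$ contained in $\Ped(A(V_j))$. Put
\[
c_j=f_j^{1/2}(1-f_{j-1})^{1/2}\cdots(1-f_1)^{1/2},\qquad e_j=c_j^*c_j.
\]
Then $\sum_je_j=1$, and the commutators $[e_j,a]$ are as small as we please. If $V_j\not\subseteq V$, then $V_j\cap V$ is zero or equals $V_l$ with $l<j$. In the latter case $f_l$ is almost a unit for $f_j^{1/2}a$. In both cases $\|e_ja\|$ is as small as we please.

Let $\delta>0$ be small, and fixed before the $f_j$ are chosen. Let $g$ be $0$ on $(-\infty,0]$, $1$ on $[\delta,\infty)$ and linear in between. Define
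\[
Q_j=g(e_j\otimes1-1\otimes\ell),\qquad\iota_j(a)=Q_j(a\otimes1)Q_j\in\Her(e_j)\otimes\Z.
\]
The image of $Q_j^2$ under $\mathrm{id}\otimes\tau_\Z$ is within $\delta$ of $e_j$, and that of $Q_j^2-Q_j^4$ has norm at most $\delta$. Hence, for $\tau\in\Delta_V$ and $\mu=\gamma\tau\otimes\tau_\Z$,
\begin{gather*}
|\mu(\iota_j(a))-\gamma\tau(a^{1/2}e_ja^{1/2})|\leq\delta\,\gamma\tau(a),\\
\mu(\iota_j(a^2)-\iota_j(a)^2)\leq(\delta+\|[Q_j^2,a\otimes1]\|)\,\gamma\tau(a).
\end{gather*}
Here $\gamma\tau(a)\leq d_{\gamma\tau}(a)$, which is bounded on $\Delta_V$. If $V_j\not\subseteq V$, then both $\|\iota_j(a)\|$ and $\gamma\tau(a^{1/2}e_ja^{1/2})$ are small.

Let $\lambda_j$ be given by Lemma \ref{bounded} for $V_j$ and $e_j$, with sufficient accuracy. Put $\theta=\bigoplus_j\lambda_j\iota_j$, and let $\theta^V$ be the sum of the terms with $V_j\subseteq V$. For these terms, restriction maps $\Delta_V$ into $\Delta_{V_j}$. So we can arrange that, for each pair $(a,V)$ and each $\tau\in\Delta_V$,
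\[
\|\theta(a)-\theta^V(a)\|<\ep,\quad|\tau\theta^V(a)-\gamma\tau(a)|<\ep,\quad\tau(\theta^V(a^2)-\theta^V(a)^2)<\ep.
\]

Now let $n\to\infty$ and $\ep\to0$. Let the pairs exhaust, for each $V$, the elements $(b-q)_+$ and $(b-q)_+^{1/2}$, with $q>0$ rational and $b$ in a countable dense set of positive contractions of $A(V)$. The resulting maps $\theta_n$ define a c.p.c.\ map $\theta\colon A\to\fB$ with $\theta(A(V))\subseteq\fB(V)$. Modulo $J(V)$, the ideal $A(V)$ lies in its multiplicative domain. For $a=(b-q)_+^{1/2}$, the numbers $\tau\theta_n^V(a)$ are bounded on $\Delta_V$ uniformly in $n$. Hence the cut-off in the definition of a limit trace $\tau$ can be omitted for $\theta_n^V(a)^2$, and
\[
\tau\theta(a^2)=\lim_\omega\tau_n(\theta_n^V(a)^2)=\lim_\omega\gamma\tau_n(a^2)=\gamma(\tau|_{B(V)})(a^2).
\]
A trace on $A(V)$ is determined by its values on the elements $(b-q)_+$, so $\theta$ is a $\gamma$-morphism.
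\end{proof}

\begin{proposition}\label{trunique}
Let $\varphi,\psi\colon A\to\fB$ be $^*$-homomorphisms that are $\gamma$-morphisms. After tensoring with $\Z$, there is a contraction $v\in\fB$ such that $v\varphi(a)-\psi(a)v$, $(1-v^*v)\varphi(a)$ and $(1-vv^*)\psi(a)$ lie in $J(V)$, for all $V\in\cL$ and $a\in A(V)$.
\end{proposition}

\begin{proof}
It is enough to arrange that $v\varphi(a)v^*-\psi(a)$ and $v^*\psi(a)v-\varphi(a)$ lie in $J(V)$. Indeed, modulo $J(V)$ we then have $|\psi(a)v-v\varphi(a)|^2=\varphi(a)^*(v^*v-1)\varphi(a)\leq0$, and symmetrically.

Fix $\ep>0$ and finitely many elements $a_i=(b_i-q_i)_+$, with $b_i\in A(V_i)_+$ and $q_i>0$. Choose lifts $\varphi_n(a_i),\psi_n(a_i)\in B(V_i)$, and for a contraction $v\in B$ put
\[
c_{i,n}(v)=(|v\varphi_n(a_i)v^*-\psi_n(a_i)|-\ep)_++(|v^*\psi_n(a_i)v-\varphi_n(a_i)|-\ep)_+.
\]
By the $\ep$-test, it suffices to verify the hypothesis of Lemma \ref{average} for all large $n$. If it fails for infinitely many $n$, we obtain limit traces $\tau_i$ on $\fB(V_i)$ such that
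\begin{equation}\label{cost}
\sum_i\big(\|v\varphi(a_i)v^*-\psi(a_i)\|_{2,\tau_i}^2+\|v^*\psi(a_i)v-\varphi(a_i)\|_{2,\tau_i}^2\big)
\end{equation}
is bounded away from zero on the unit ball of $\fB$. Since $\tau_i\varphi=\tau_i\psi$ on $A(V_i)$, the expression \eqref{cost} is at most
\begin{equation}\label{cost2}
4\sum_i\big(\tau_i(\psi(a_i)^2)-\tau_i(\psi(a_i)v\varphi(a_i)v^*)\big).
\end{equation}

The trace $\tau_i$ is densely finite on the ideal $G_i$ of $\fB$ generated by $\varphi(A(V_i))$ and $\psi(A(V_i))$. Extend it to a normal semifinite trace on $G_i^{**}$, and then by zero to $\fB^{**}$. Now \eqref{cost2} is $\sigma$-strong$^*$ continuous on the unit ball of $\fB^{**}$. By Kaplansky's theorem, we reach a contradiction once we make it arbitrarily small there.

Split $\fB^{**}$ into finitely many central summands $N$, on each of which $\tau_i$ is faithful for $i$ in some set $S$ and zero for the other $i$. We work in one such summand, with $S\neq\emptyset$. For $i\in S$, the support projections of $\varphi(a_i)$ and $\psi(a_i)$ have finite $\tau_i$-trace. So the supremum $r$ of all these projections is finite. Both $\varphi$ and $\psi$ map the nuclear algebra $F=\Her(\sum_{i\in S}a_i)$ into $rNr$.

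Let $\mu$ be a normal trace on $N$ that is dominated by all $\tau_i$, $i\in S$. It descends to a densely finite trace on the image of $G_i$ in $E(V_i)_b$. If $a=(b-q)_+$ with $b\in A(V_i)_+$ and $q>0$, then by Proposition \ref{quotient}(i) the element $\varphi(a)\oplus-\psi(a)$ lies in a unital corner of matrices over this image. Proposition \ref{quotient}(iii) then gives $\mu\varphi(a)=\mu\psi(a)$. Therefore $\mu\varphi=\mu\psi$ on $\sum_{i\in S}A(V_i)$, and in particular on $F$.

The traces $\mu$ determine the center-valued trace of $rNr$. By Theorem \ref{connes}(ii) there are unitaries $v\in rNr$ such that $v\varphi(a_i)v^*$ approaches $\psi(a_i)$ $\sigma$-weakly. As $\psi(a_i)$ is $\tau_i$-integrable, the contribution of $N$ to \eqref{cost2} tends to zero.
\end{proof}

The next result rests on the following description of a finite lattice $\Lambda=\Lambda_n$. Choose a maximal chain $0=I_0\subset I_1\subset\dots\subset I_m$ in $\Lambda$. By distributivity there is a smallest $U_j\in\Lambda$ that is contained in $I_j$ and not in $I_{j-1}$. For $V\in\Lambda$, either $U_j\subseteq V$ or $U_j\cap V\subseteq I_{j-1}$, and $V$ is the sum of the $U_j$ that it contains. Choose a representation of
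\[
S_j=D(U_j)/D(U_j\cap I_{j-1})
\]
as in Proposition \ref{DE}, and let $\sigma_j$ be its canonical extension to $D$. Then, for $V\in\Lambda$,
\begin{equation}\label{sigma}
\sigma_j(D(V))\neq0\iff U_j\subseteq V.
\end{equation}

\begin{proposition}\label{stableunique}
Let $\alpha,\beta\colon D\to\fM$ be $J$-multiplicative. Suppose that, for all $V\in\cL$, we have $(\alpha-\beta)(D(V))\subseteq\fB(V)$ and the resulting Cuntz pair induces the zero map $K_0(D(V))\to K_0(E(V))$. Then there are a $^*$-homomorphism $\sigma\colon D\to\fM$ and a unitary $u\in M_2(\fM)$ such that, for all $V\in\cL$ and $c\in D(V)$,
\[
(u-1)(\alpha\oplus\sigma)(c)\in\fB(V),\qquad u(\alpha\oplus\sigma)(c)u^*-(\beta\oplus\sigma)(c)\in J(V).
\]
\end{proposition}

\begin{proof}
The unitaries satisfying the first condition form a group, and conjugating by one of them preserves the hypotheses. To see this for $K_0$, work modulo $J(V)$. Let $P$ be the image of a projection over the unitization of $D(V)$, and let $P_0$ be its scalar part. Up to sign, the class of the pair $(uPu^*,P)$ is the index of $PuP+1-P$. This element is congruent modulo $E(V)$ to the unitary $P_0uP_0+1-P_0$, so the index is zero.

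By the $\ep$-test it suffices to prove the statement with $\cL$ replaced by $\Lambda=\Lambda_n$. We argue by induction along the chain $(I_j)$. Put $d=\alpha-\beta$, and suppose that $d(D(V))\subseteq J(V)$ for all $V\in\Lambda$ contained in $I_{j-1}$. Write $U=U_j$. Let $H$ be the set of those $x\in\fB(U)$ such that, for all $V\in\Lambda$ and $b\in D(V)$,
\begin{equation}\label{H}
\beta(b)x,\ x\beta(b)\in\fB(V),\quad\text{and}\quad\beta(b)x,\ x\beta(b)\in J(V)\ \text{ if }V\subseteq I_{j-1}.
\end{equation}
This is a hereditary subalgebra of $\fB(U)$. It is unchanged if $\beta$ is replaced by $\alpha$, and it is invariant under multiplication by $\alpha(D)$ and $\beta(D)$. For $b\in D(V)$ and $c\in D$ we have
\[
\beta(b)d(c)\equiv d(bc)-d(b)\alpha(c)\pmod{J(V)},
\]
and it follows that $d(D(U))\subseteq H$.

Let $\bar H$ be the image of $H$ in $E(U)$. Since $J(U\cap I_{j-1})\subseteq J(U)$, the ideal $D(U\cap I_{j-1})$ acts as zero on $\bar H$. Thus $\alpha$ and $\beta$ define a Cuntz pair $S_j\to\mathcal M(\bar H)$. By admissibility, $K_0(D(U))\to K_0(S_j)$ is onto. By Proposition \ref{quotient}(ii), $K_0(\bar H)\to K_0(E(U))$ is injective. So this Cuntz pair vanishes on $K_0$, and Proposition \ref{DE} applies to it.

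As $K_1(\bar H)=0$, the unitaries we obtain lift to unitaries $u\in1+H\otimes\K$. By \eqref{sigma}, if $\sigma_j(D(V))\neq0$, then $\fB(U)\subseteq\fB(V)$ and $V\not\subseteq I_{j-1}$. Hence $u-1$ satisfies \eqref{H} with $\beta\oplus\sigma_j$ in place of $\beta$. The $\ep$-test now gives a single unitary $u$ with this property for which
\[
u(\alpha\oplus\sigma_j)(c)u^*-(\beta\oplus\sigma_j)(c)\in J(U)\qquad(c\in D(U)).
\]

Replace $\alpha$ by $u(\alpha\oplus\sigma_j)u^*$ and $\beta$ by $\beta\oplus\sigma_j$. By \eqref{H}, the inductive hypothesis still holds for $V\subseteq I_{j-1}$, and it now holds for $U$ as well. Any other $V\in\Lambda$ contained in $I_j$ equals $U+(V\cap I_{j-1})$. This completes the induction.
\end{proof}

\section{Relative commutants}

Our next task is to absorb errors that lie in the trace-kernel ideals. For a $^*$-homomorphism $\Pi\colon A\to\fM$ put
\begin{align*}
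\cC&=\fM\cap\Pi(A)',\\
\cP&=\{x\in\cC\mid\Pi(A(V))x\subseteq\fB(V)\text{ for all }V\in\cL\},\\
\cH&=\{x\in\fM\mid\Pi(A(V))x,\ x\Pi(A(V))\subseteq J(V)\text{ for all }V\in\cL\},
\end{align*}
and $\cI=\cC\cap\cH$. Then $\cI\subseteq\cP$ are ideals of $\cC$, and $1-\Pi(1)\in\cI$. We write $\cC_\Pi$, $\cI_\Pi$ when $\Pi$ needs to be specified.

\begin{lemma}\label{correct}
For every separable subset $X\subseteq\cH$ there is a positive contraction $e\in\cI$ that acts as a unit on $X$. If $t\in\fM$ and $[t,\Pi(A(V))]\subseteq J(V)$ for all $V\in\cL$, then $t\in\cC+\cH$.
\end{lemma}

\begin{proof}
As $\cH$ is an ideal of $\Pi(A)+\cH$, the first statement follows from the $\ep$-test applied to a quasicentral approximate unit. For the second, the identity $\Pi(b)[t,\Pi(a)]=[t,\Pi(ba)]-[t,\Pi(b)]\Pi(a)$ and its mirror image show that $X=[t,\Pi(A)]\subseteq\cH$. With $e$ as above, $(1-e)t\in\cC$ and $et\in\cH$.
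\end{proof}

\begin{definition}
A positive contraction $y\in\cC$ with $\Pi(1)y\in\fB$ is \emph{large} if, whenever $V\ll W$ in $\cL$, there are $b\in A(W)_+$, constants $C,\delta>0$, and a positive lift $(c_n)$ of $\Pi(b)y$ in $B$ such that
\[
\tau(z_V)\leq C\,\tau((c_n-\delta)_+)\quad\text{for all large $n$ and all traces $\tau$ on $B$.}
\]
A $^*$-homomorphism $\varphi\colon A\to\fB$ is \emph{large} if $\varphi(1)$ is large in $\cC_\varphi$.
\end{definition}

Since $\delta$ can be decreased, the choice of lift is irrelevant. Largeness passes to bigger elements, and from $y$ to $y\otimes c$ for $c\in\Z_+$ of norm one. The following is our substitute for property (SI).

\begin{proposition}\label{SI}
Let $y\in\cC$ be large, let $f\in\cC_+$ satisfy $fy=0$, and let $x\in\cI_+$ satisfy $x=\Pi(1)x$. After tensoring with $\Z$, there is $w\in\cC$ with $w^*w=x$ and $fw=0$.
\end{proposition}

\begin{proof}
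Replace $y$ by $\Pi(1)y$ and $f$ by $f+1-\Pi(1)$. Let $(\Pi_n)$ be a c.p.c.\ lift of $\Pi$ and let $(f_n)$ be a positive lift of $f$. Let $\mathcal S$ be the set of maps $A\to\fB$ of the form
\begin{equation}\label{cone}
\psi(a)=\Big(\sum_iv_{n,i}^*\Pi_n(a)v_{n,i}\Big)_n,
\end{equation}
where, for each $n$, $(v_{n,i})_i$ is a finite family in $B$, and
\[
\sup_n\Big\|\sum_iv_{n,i}^*v_{n,i}\Big\|<\infty,\qquad\Big\|\sum_iv_{n,i}v_{n,i}^*\Big\|\to0,\qquad\Big\|\sum_iv_{n,i}^*f_nv_{n,i}\Big\|\to0.
\]
This is an operator convex cone. A diagonal argument shows that it is point-norm closed, because the first of the three sums represents $\psi(1)$.

We claim that $\eta=\Pi(\cdot)x$ belongs to $\mathcal S$. By Theorem \ref{separation}, we need $\eta(a)\in\mathcal S(a)$ for $a\in A_+$. Now $a$ is a limit of elements of ideals $A(V)$ with $V\ll W\subseteq I(a)$ and $V,W\in\cL$, and $\eta(A(V))\subseteq J(V)$. It is therefore enough to prove that $J(V)\subseteq\mathcal S(b)$, where $b\in A(W)_+$, $(c_n)$ and $\delta$ are given by largeness.

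Any $h\in J(V)_+$ has a positive lift $(h_n)$ such that $d_\tau(h_n)\leq\ep_n\tau(z_V)$ for all traces $\tau$, where $0<\ep_n\to0$. By largeness and strict comparison, there are $N_n\to\infty$ with $N_n[h_n]\leq[(c_n-\delta)_+]$ for large $n$. Hence there are $v_{n,1},\dots,v_{n,N_n}\in\overline{(c_n-\delta)_+B}$ with
\[
v_{n,i}^*v_{n,j}=\delta_{ij}N_n^{-1}(h_n-1/n)_+.
\]
They define an element $\psi\in\mathcal S$. Since $\Pi(b)\geq\Pi(b)y$, we have $\psi(b)\geq\delta h$. This proves the claim.

Write $\eta$ in the form \eqref{cone}. Fix $n$ and drop it from the notation. Put $\psi(c)=\sum_iv_i^*cv_i$ for $c\in\mathcal M(B)$. Let $L_i,L_i'$ be the creation operators on the full Fock space that correspond to an orthonormal family, and put
\[
Y=\sum_iv_i\otimes(L_i+L_i^*),\qquad Y'=\sum_iv_i\otimes(L_i'+L_i'^*).
\]
We have $\|\sum v_i\otimes L_i^*\|^2=\|\sum v_iv_i^*\|$. Therefore, for contractions $c\in\mathcal M(B)$,
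\begin{equation}\label{free}
Y^*(c\otimes1)Y\approx\psi(c)\otimes1\approx Y'^*(c\otimes1)Y',\qquad Y^*(c\otimes1)Y'\approx0,
\end{equation}
with errors that tend to zero as $n\to\infty$. By \cite{HT}, the C$^*$-algebra generated by a semicircular system embeds unitally in $\prod M_k/\bigoplus M_k$. As $B$ is nuclear, for any finite set of elements $c$ we can thus achieve \eqref{free} with $Y,Y'\in B\otimes M_k$, for some $k$.

By \cite[Proposition 5.1]{RW} there are a c.p.c.\ order zero map $\iota\colon M_k\to\Z$ and $s\in\Z$ with $s^*s=1-\iota(1)$ and $\iota(1)s=s$. Put
\[
w=(\mathrm{id}\otimes\iota^{1/2})(Y)+(\mathrm{id}\otimes\iota^{1/2})(Y')(1\otimes s)\in B\otimes\Z.
\]
Then $w^*(c\otimes1)w\approx\psi(c)\otimes(\iota(1)+s^*s)=\psi(c)\otimes1$.

We use this for $c=1$, $c=f_n$ and $c=\Pi_n(a)$, with $a$ in finite sets that increase to a dense set. The resulting sequence $w$ satisfies $fw=0$ and $w^*\Pi(a)w=\Pi(a)x$ for all $a\in A$. In particular $w^*w=x$. Expanding $|\Pi(a)w-w\Pi(a)|^2$ shows that $w\in\cC$.
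\end{proof}

A $\gamma$-morphism need not be large; if $B$ is traceless, the zero map is one. The next lemma remedies this.

\begin{lemma}\label{enlarge}
Let $\rho\colon A\to\fM$ be a $^*$-homomorphism and let $\theta$ be a $\gamma$-morphism. Let $y_1\in\cC_\rho$ be a positive contraction such that $\rho(a)y_1-\theta(a)\in J(V)$ for all $V\in\cL$ and $a\in A(V)$. After tensoring with $\Z$, there are a $^*$-homomorphism $\sigma\colon A\to\fM$ and a positive contraction $y_0\in\sigma(1)\cI_\sigma$ such that $y_1\oplus y_0$ is large in $\cC_{\rho\oplus\sigma}$.
\end{lemma}

\begin{proof}
For each pair $V\ll W$ in $\cL$, choose $V\ll V_1\ll V_2\ll W$ in $\cL$. By \eqref{zsmall} and the continuity of $\gamma^{-1}$ at zero, there are a positive contraction $b_1\in A(V_1)$ and $C\geq1$ with $\tau(z_V)\leq C\gamma\tau((b_1-\frac12)_+)$ for $\tau\in T(B(V_1))$. Let $(c_n)$ be a positive lift of $\rho(b_1)y_1$ in $B(V_1)$. Since $\rho(\cdot)y_1$ is a $\gamma$-morphism, \eqref{uniform} gives $0<\ep_n\to0$ such that
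\[
\tau(z_V)\leq C\tau((c_n-\tfrac12)_+)+\ep_n\tau(z_{V_1})
\]
for all traces $\tau$. Choose also a positive contraction $b_2\in A(W)$ with $V_2\subseteq I((b_2-\frac12)_+)$.

It suffices to find $\sigma=(\sigma_n)$ and $y_0=(y_{0,n})\in\cI_\sigma$ such that, for each pair, all large $n$ and all traces $\tau$,
\begin{equation}\label{test}
\ep_n\tau(z_{V_1})\leq\tau\big((y_{0,n}^{1/2}\sigma_n(b_2)y_{0,n}^{1/2}-\tfrac12)_+\big).
\end{equation}
Indeed, $b=b_1+b_2$ then witnesses largeness, and we may multiply $y_0$ by $\sigma(1)$. We regard \eqref{test} as a test with values in $\{0,1\}$. By the $\ep$-test we need only consider finitely many conditions, which involve ideals from a finite lattice $\Lambda$.

Tensor the $j$-th representation in \eqref{sigma} with the Hilbert module $B(U_j)$, sum over $j$, and use Kasparov's stabilization theorem. This gives $\sigma'\colon A\to\mathcal M(B)$ such that $\sigma'(A(U))B$ generates $B(U)$ for every $U\in\Lambda$. Let $h$ be far out in an approximate unit of $B$ that is quasicentral for $\sigma'(A)$. Then $V_1\ll I((h^{1/2}\sigma'(b_2)h^{1/2}-\frac12)_+)$. Now take the constant sequences $\sigma'\otimes1$ and $h\otimes t$, where $t\in\Z_+$ has norm one and very small trace. They almost commute, and $|\sigma'(a)h\otimes t|_U$ is small for the given elements $a\in A(U)$. Finally, \eqref{test} holds for large $n$ by \eqref{zsmall}, because $\ep_n\to0$.
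\end{proof}

\section{Classification}

For $^*$-homomorphisms $\alpha,\beta\colon A\to\fM$, write $\alpha\simeq\beta$ if there are a $^*$-homomorphism $\sigma\colon A\to\fM$ and a partial isometry $v$ such that
\[
v^*v=(\alpha\oplus\sigma)(1),\qquad v(\alpha\oplus\sigma)v^*=\beta\oplus\sigma,
\]
and $(v-1)(\alpha\oplus\sigma)(A(V))\subseteq\fB(V)$ for all $V\in\cL$. This is an equivalence relation. It is compatible with direct sums, and common summands can be cancelled.

\begin{proposition}\label{uniqueness}
Let $\varphi,\psi\colon A\to\fB$ be large $^*$-homomorphisms that are $\gamma$-morphisms. If $\varphi\simeq\psi$, then there is $v\in\fB$ with $v^*v=\varphi(1)$ and $v\varphi(\cdot)v^*=\psi$.
\end{proposition}

\begin{proof}
By Theorem \ref{Zfacts}(i), we may tensor with $\Z$ finitely many times. Let $\sigma$ witness that $\varphi\simeq\psi$, and put $\Pi=\varphi\oplus\psi\oplus\sigma$. Let $p,q,r\in\cC$ be the projections $\varphi(1)$, $\psi(1)$ and $\sigma(1)$ in their respective positions. Then $p,q\in\cP$, and the hypothesis gives a partial isometry in $r+\cP$ from $p+r$ to $q+r$. Hence $[p]=[q]$ in $K_0(\cP)$.

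By Proposition \ref{trunique} and Lemma \ref{correct}, we may assume that $p$ and $q$ are equivalent in $\cP/\cI$. Let $\mathcal G$ be the ideal generated by $p$ and $\cI$; it is also generated by $q$ and $\cI$. Then $[p]-[q]\in K_0(\mathcal G)$ is the image of some $\xi\in K_0(\cI)$. As $\xi$ vanishes in $K_0(\cP)$, it is the index of a unitary $w\in1+M_k(\cP/\cI)$. Replacing $\Pi$ by a multiple, we take $k=1$.

We claim that the $K_1$-class of $w$ becomes zero after adding a further summand to $\Pi$. Let $\chi\colon \mathrm C(\mathbb T)\to\tilde\cP$ be a unital completely positive lift of $f\mapsto f(w)$. On $D=A\otimes \mathrm C(\mathbb T)$ define
\[
\alpha(a\otimes f)=\Pi(a)\chi(f),\qquad\beta(a\otimes f)=f(1)\Pi(a).
\]
These maps are $J$-multiplicative, and their difference maps $D(V)$ into $\fB(V)$. They agree on $A\otimes1$, and $K_0(A(V))\to K_0(D(V))$ is onto because $K_1(A(V))=0$. So Proposition \ref{stableunique} applies, and gives $\sigma'\colon D\to\fM$ and a unitary $u$.

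Replace $\Pi$ by $\Pi\oplus\sigma'|_A$, and form $\cC$, $\cP$, $\cI$ and $\mathcal G$ anew. By Lemma \ref{correct}, $u$ determines a unitary $\bar u\in1+\cP/\cI$. Let $z$ be the image under $\sigma'$ of the generator of $\mathrm C(\mathbb T)$. In $\cC/\cI$ the element $1\oplus z$ is unitary, and $\bar u(w\oplus z)\bar u^*=1\oplus z$. Thus
\[
w\oplus1=\bar u^*(1\oplus z)\bar u(1\oplus z)^*.
\]
Conjugation by a unitary multiplier acts trivially on K-theory, so $[w\oplus1]=0$ in $K_1(\cP/\cI)$. This proves the claim, and shows that $[p]=[q]$ in $K_0(\mathcal G)$.

Both $p$ and $q$ are large. By Proposition \ref{SI}, the $^*$-homomorphism $x\mapsto\Pi(1)x\otimes1$ maps $\mathcal G$ into the ideal of $\cC_{\Pi\otimes1}$ generated by $p\otimes1$, and also into the one generated by $q\otimes1$. So, after tensoring with $\Z$, the projections $p$ and $q$ are full in $(p+q)\cC(p+q)$ and have the same class in its $K_0$-group. We tensor with $\Z$ once more and apply Theorem \ref{Zfacts}(iii). It shows that $p$ and $q$ are equivalent in $\cC$, which is the assertion.
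\end{proof}

\begin{proposition}\label{existence}
There is a $^*$-homomorphism $A\to B$ that induces the given isomorphism $\Inv(A)\to\Inv(B)$. Any two such maps are conjugate by a partial isometry in $B_\infty$.
\end{proposition}

\begin{proof}
A $^*$-homomorphism that induces the given isomorphism is a $\gamma$-morphism, and it is large by \eqref{zsmall}. Two such maps satisfy $\varphi\simeq\psi$, by Proposition \ref{bentmann}(ii) applied to each $\Lambda_n$. So uniqueness follows from Proposition \ref{uniqueness}. We prove existence in three steps.

\emph{Step 1: a Cuntz pair with the right traces.} By Proposition \ref{bentmann}(i), there is a $\Lambda_n$-equivariant Cuntz pair $(\rho_n,\pi_n)$ that induces $\kappa$ on the members of $\Lambda_n$. These pairs define $\rho^0,\pi^0\colon A\to\fM$. Since $B(V)$ is stable, $K_0(\fB(V))=\prod K_0(B(V))/\bigoplus K_0(B(V))$; see \cite[Section 2.7]{WY}. Hence $(\rho^0,\pi^0)$ induces the map \eqref{thetaK} for every $V\in\cL$.

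Let $\theta$ be a $\gamma$-morphism (Proposition \ref{trexist}). Then Proposition \ref{stableunique} applies to $0\oplus\rho^0$ and $\theta\oplus\pi^0$, and gives $\sigma$ and $u$. Put
\[
\rho=u(0\oplus\rho^0\oplus\sigma)u^*,\qquad\pi=0\oplus\pi^0\oplus\sigma,\qquad P=1\oplus0\oplus0.
\]
Regard $\theta$ as a map into the corner $P$. Then
\begin{equation}\label{close}
\rho(a)-\theta(a)-\pi(a)\in J(V)\qquad(V\in\cL,\ a\in A(V)).
\end{equation}

\emph{Step 2: subtracting $\pi$ from $\rho$.} Let $\Pi=\pi\oplus\rho$, and let $r_\pi,r_\rho\in\cC$ be the projections $\pi(1)\oplus0$ and $0\oplus\rho(1)$. View $1-P$ as an operator from the first summand to the second. By \eqref{close} and Lemma \ref{correct}, it agrees modulo $\cH$ with a contraction $T\in r_\rho\cC r_\pi$, and $r_\pi-T^*T\in\cI$. Choose continuous $g,h\colon[0,1]\to[0,1]$ with $gh=0$ and $g(1)=h(0)=1$. Put
\[
T_1=Tg(T^*T),\qquad y_1=r_\rho h(TT^*).
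\]
Then $y_1T_1=0$ and $T_1-T\in\cI$. For $a\in A(V)$ we have $\rho(a)y_1\equiv\rho(a)P\equiv\theta(a)$ modulo $J(V)$.

Lemma \ref{enlarge} gives $\sigma'$ and $y_0$, and Lemma \ref{correct} gives a positive contraction $e\in\cI_{\sigma'}$ with $ey_0=y_0$. Add $\sigma'$ as a summand to both $\pi$ and $\rho$, and put
\[
S_0=T_1\oplus\sigma'(1)(1-e),\qquad y=y_1\oplus y_0,\qquad x=r_\pi-S_0^*S_0.
\]
Now $y\leq r_\rho$ is large, $yS_0=0$, and $x\in\cI_+$.

Tensor with $\Z$ and choose orthogonal elements $c_1,c_2\in\Z_+$ of norm one. Apply Proposition \ref{SI} to $y\otimes c_1$, to $x$, and to
\[
f=1-r_\rho+S_0S_0^*+1\otimes c_2.
\]
We obtain $w\in\cI$ such that $S=S_0+w$ satisfies $S^*S=r_\pi$, $SS^*\leq r_\rho$ and $(y\otimes c_2)S=0$. Define a $^*$-homomorphism by
\[
\varphi(a)=\rho(a)(r_\rho-SS^*).
\]
It agrees with $\theta$ on $A(V)$ modulo $J(V)$, so it is a $\gamma$-morphism. It is large, since $\varphi(1)\geq y\otimes c_2$. The partial isometry $\left(\begin{smallmatrix}0&0\\ \varphi(1)&S\end{smallmatrix}\right)$ shows that $\varphi\oplus\pi\simeq0\oplus\rho$. By the first property of $u$ in Proposition \ref{stableunique}, it follows that
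\begin{equation}\label{class}
\varphi\oplus\pi^0\simeq0\oplus\rho^0.
\end{equation}

\emph{Step 3: descending to $B$.} Let $r\colon\mathbb N\to\mathbb N$ tend to infinity, and let $r^*$ be the endomorphism $(x_n)\mapsto(x_{r(n)})$ of $\fM$. Then $r^*\varphi$ is large, and it is a $\gamma$-morphism by \eqref{uniform}. Apply Proposition \ref{bentmann}(ii) to the Cuntz pair $(\rho_n\oplus\pi_{r(n)},\pi_n\oplus\rho_{r(n)})$ and the lattice $\Lambda_{\min(n,r(n))}$. This gives $\rho^0\oplus r^*\pi^0\simeq\pi^0\oplus r^*\rho^0$. Combining it with \eqref{class} and with the image of \eqref{class} under $r^*$, we get $\varphi\simeq r^*\varphi$.

By Proposition \ref{uniqueness}, the map $\varphi\oplus0$ is unitarily equivalent to all its reparametrizations. By \cite[Theorem 4.3]{G1}, a map with this property is unitarily equivalent to a constant one, say $\varphi_0\colon A\to B$.

We have $\varphi_0(A(V))\subseteq B(V)$ for $V\in\cL$. Apply largeness to the trace that is zero on the ideal generated by $\varphi_0(A(W))$ and infinite elsewhere. It shows that this ideal contains $B(V)$ whenever $V\ll W$. Hence $\varphi_0$ induces the given lattice isomorphism. If $V\ll I$, a trace in $T(I)$ restricts to a multiple of an element of $\Delta_V$, by \eqref{zsmall}. So \eqref{uniform} shows that $\varphi_0$ induces $\gamma$. By \eqref{class} it induces $\kappa$ on $K_0(A)$, and therefore on the subgroups $K_0(I)$.

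Finally, the algebra that has replaced $B$ in the course of the proof is isomorphic to the original one, by an isomorphism that respects the identification of their invariants.
\end{proof}

We can now prove the main results.

\begin{theorem}\label{classification}
Let $A$ and $B$ be unital, admissible, $\Z$-stable C$^*$-algebras. Every unital isomorphism $\Inv(A)\to\Inv(B)$ is induced by a $^*$-isomorphism $A\to B$, which is unique up to approximate unitary equivalence.
\end{theorem}

\begin{proof}
Proposition \ref{existence} gives $\varphi\colon A\to B\otimes\K$. The projection $\varphi(1)$ is full and has class $[1_B]$. By Theorem \ref{Zfacts}(iii), we may thus assume that $\varphi$ is a unital map into $B$. For unital maps into $B$, conjugacy by a partial isometry in $(B\otimes\K)_\infty$ amounts to approximate unitary equivalence, and this gives uniqueness.

In the same way we obtain a unital map $\psi\colon B\to A$ that induces the inverse isomorphism. Then $\psi\varphi$ and $\varphi\psi$ are approximately inner. By Elliott's intertwining argument, $\varphi$ is approximately unitarily equivalent to an isomorphism.
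\end{proof}

\begin{theorem}\label{main}
Let $A$ and $B$ be separable, nuclear, $\Z$-stable C$^*$-algebras without $K_1$ obstructions, all of whose ideals satisfy the UCT. The following conditions are equivalent:
\begin{enumerate}[\rm(i)]
\item $A\cong B$.
\item There is an isomorphism $\Cu(\tilde A)\to\Cu(\tilde B)$ that preserves $[1]$ and maps $\Cu(A)$ onto $\Cu(B)$.
\end{enumerate}
If $A$ and $B$ are unital, they are also equivalent to:
\begin{enumerate}[\rm(i)]
\setcounter{enumi}{2}
\item There is an isomorphism $\Cu(A)\to\Cu(B)$ that maps $[1_A]$ to $[1_B]$.
\end{enumerate}
The $^*$-isomorphism can be chosen to induce the same maps on ideals, $K_0$-groups and traces as the given isomorphism of Cuntz semigroups.
\end{theorem}

\begin{proof}
Clearly (i) implies the other conditions. That (iii) implies (i) follows from Proposition \ref{cuinv} and Theorem \ref{classification}.

Assume (ii). The algebras $\tilde A$ and $\tilde B$ are admissible and have no $K_1$ obstructions. The same two results give an isomorphism $\tilde A\otimes\Z\to\tilde B\otimes\Z$ with the prescribed action on ideals. It restricts to an isomorphism $A\otimes\Z\to B\otimes\Z$, and we conclude by Theorem \ref{Zfacts}(i).
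\end{proof}

Let $\mathcal W$ denote the Razak-Jacelon algebra.

\begin{corollary}\label{stable}
Two admissible $\Z$-stable C$^*$-algebras are stably isomorphic if, and only if, their invariants $\Inv$ are isomorphic. In particular, if $A$ and $B$ are separable and nuclear and have isomorphic topological cones of traces, then $A\otimes\mathcal W\otimes\K\cong B\otimes\mathcal W\otimes\K$.
\end{corollary}

\begin{proof}
A stable algebra $A$ has no non-zero unital quotients and no non-zero bounded traces, so $\Inv(A)$ determines $\Inv(\tilde A)$ and the class of the unit. We may then argue as in the proof of Theorem \ref{main}. For the second statement, $\mathcal W$ is $\Z$-stable and the subquotients of $A\otimes\mathcal W$ are KK-equivalent to zero. Hence $A\otimes\mathcal W$ is admissible, and its invariant is determined by the cone of traces of $A$ (see \cite[Section 3]{ERS}).
\end{proof}

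\begin{remark}
Suppose that the unital algebras in Theorem \ref{main} are $\mathrm C(X)$-algebras, and that the isomorphism in (iii) preserves the action of $\Cu(\mathrm C(X))$ defined in \cite{ABP}. Then the resulting $^*$-isomorphism maps $\mathrm C_0(U)A$ onto $\mathrm C_0(U)B$ for every open set $U$, and so it is $\mathrm C(X)$-linear. Our hypothesis on $K_1$ concerns the ideals of the algebra itself, whereas in \cite{ABP} it is imposed on the fibers of a field. A unital field over $[0,1]$ usually has ideals with non-zero $K_1$, and in that case our theorem applies to its fibers but not to the field.
\end{remark}

\begin{remark}
If $\Z$-stability is dropped from Theorem \ref{main}, the proof still shows that either of (ii) and (iii) implies $A\otimes\Z\cong B\otimes\Z$. According to the recent preprint \cite{OAI}, which we have not used, $\Z$-stability of a separable nuclear algebra follows from comparison and divisibility properties of its Cuntz semigroup. Granting that result, this hypothesis can also be read off from the invariant.
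\end{remark}

\end{document}
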